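# Exact linearization of the Schrödinger inverse problem by minors of local Cauchy data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the recovery of a bounded potential $q$ in $\Delta u+qu=0$, on a ball of $\mathbb R^n$, $n\ge3$, from Cauchy data on an arbitrarily small part of the boundary. We form the response matrix between two small arrays and perform Gaussian elimination on it. The normalized logarithm of the determinant of the last pivot block converges to an explicit *linear* transform of $q$, which we invert in closed form. No assumption of smallness, sign, regularity or non-resonance is needed. Consequently, at any fixed frequency, every compact convex class of piecewise linear potentials admits a strongly convex misfit functional built from finitely many local measurements.

## 1. Introduction

The aim of this paper is to reduce a nonlinear inverse problem exactly to a linear one. The problem is to find $q$ in

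$$\Delta u+qu=0 \tag{1.1}$$

from Cauchy data on an open portion $\Sigma$ of the boundary of a ball $B$. It includes the Helmholtz equation at a fixed frequency $k$, where $q=k^2c^{-2}$ and $c$ is the wave speed.

The result is easiest to state when $n=3$ and the Dirichlet-to-Neumann map $\Lambda_q$ exists. Place triangular arrays with $N+1$ rows and spacing $\varepsilon$ at two points $x,y\in\Sigma$. Let $D_N[q]$ be the determinant of the matrix of $\Lambda_q$ between the two arrays. We prove that, for every $q\in L^\infty(B)$,

$$\lim_{N\to\infty}\lim_{\varepsilon\to0}\frac{D_N[q]\,D_{N-1}[0]}{D_N[0]\,D_{N-1}[q]}=\exp\left(\frac{|x-y|}{4\pi}\int_B\frac{q(z)\,dz}{|z-x|\,|z-y|}\right). \tag{1.2}$$

The right side is the Rytov approximation of diffraction tomography [De] for one source and one receiver in free space. For a single pair it is correct only to first order in $q$. Formula (1.2) says that it becomes exact when the single measurement is replaced by a quotient of large minors.

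The motivation comes from full waveform inversion. Alessandrini, de Hoop, Gaburro and Sincich [ADGS], following [AV, BdHQ], proved Lipschitz stability for piecewise linear potentials from local Cauchy data. They singled out the design of the misfit functional and the convergence of iterative schemes as the underlying questions. Lipschitz stability gives convergence from a starting model close to the true one [dHQS], but says nothing about distant starting models. An exact linearization removes this restriction.

Uniqueness from full data is due to Sylvester and Uhlmann [SU], and reconstruction to Nachman [Na] and Novikov [No]. For partial data, Kenig, Sjöstrand and Uhlmann [KSU] introduced logarithmic weights, and Nachman and Street [NS] made their argument constructive. Isakov [Is] treated flat and spherical inaccessible boundaries by reflection. The linearized local problem was solved in [DKSU].

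Uniqueness from an arbitrary patch was settled recently. Building on [OAI], Cârstea, Feizmohammadi, Krupchyk and Uhlmann [CFKU, Corollary 1.6] prove it for bounded potentials on any smooth compact manifold; see also [CGO]. Their argument compares two potentials with equal data. Thus uniqueness is not new here. The new result is that the linearized data can be computed from the nonlinear data by finite linear algebra and two limits.

For finitely many unknowns, Alberti and Santacesaria [AS] gave a globally convergent scheme using complex geometrical optics solutions on the whole boundary. Harrach [Ha] recast the piecewise constant conductivity problem as a semidefinite program. The Born approximation of [BCMM] is built linearly from matrix elements of $\Lambda_q$, and in general differs from $q$. Minors of response matrices are a classical tool for planar resistor networks [CIM].

The proof has three parts.

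I) *Elimination.* A Möbius map turns $B$ into a cylinder with $x$ and $y$ at its ends. Eliminating the first $N$ rows of the arrays replaces the Green function by a truncated one, of the type used by Jerison and Kenig [JK]. Its weighted norm is $O(1/N)$, whether or not (1.1) is resonant.

II) *The determinant.* The pivot block is then the identity plus a linear term of size $1/N$, up to $O(1/N^2)$. Its determinant isolates the trace of the linear term. We evaluate this trace by the addition theorem, as in the theory of eigenvalue clusters [We].

III) *The linear problem.* The limit is the X-ray transform of a real analytic function whose derivatives are moments of $q$.

The method needs a domain conformal to a ball, and we do not know an analogue for general domains. It does not remove the exponential instability of the problem [Ma], and we make no claim of numerical efficiency.

Section 2 contains the definitions and the results. Section 3 states three auxiliary propositions and derives the results from them. The propositions are proved in Section 4.

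## 2. Main results

### 2.1. Definitions and preliminaries

Let $B$ be the unit ball of $\mathbb R^n$, $n\ge3$. Let $\Sigma\subset\partial B$ be open and non-empty, and put $\omega_n=|\partial B|$. All pairings are bilinear.

**Definition 2.1.** The *local Cauchy data* of $q\in L^\infty(B;\mathbb C)$ form the space $\mathcal C_q$ of pairs $(u|_{\partial B},\partial_\nu u|_\Sigma)$, where $u\in H^1(B)$ solves (1.1) and $u|_{\partial B}$ is supported in $\Sigma$.

Fix distinct points $x,y\in\Sigma$. An inversion centred at $y$, followed by a similarity, gives a Möbius map

$$\Psi:B\to\mathbb R^n_+=\{\xi_n>0\},\qquad |\Psi(z)|=\frac{|z-x|}{|z-y|}.$$

Fix a real $\varphi\in C_c^\infty(\mathbb R^{n-1})$ with $\int\varphi=1$. For a multi-index $a\in\mathbb N_0^{n-1}$ and $z\in\partial B$, set

$$f_a(z)=|z-y|^{2-n}\varphi\Big(\frac{\Psi(z)}{\varepsilon}-a\Big),\qquad g_a(z)=|z-x|^{2-n}\varphi\Big(\frac{\Psi(z)}{\varepsilon|\Psi(z)|^2}-a\Big).$$

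These are bumps of size $\varepsilon$, arranged on lattices near $x$ and near $y$. The *receiver* and *source arrays* are

$$\mathcal F_N=\operatorname{span}\{f_a:|a|\le N\},\qquad \mathcal G_N=\operatorname{span}\{g_a:|a|\le N\},$$

where $|a|=a_1+\dots+a_{n-1}$. For fixed $N$ and small $\varepsilon$, their elements are supported in $\Sigma$.

Given $g\in\mathcal G_N$, the *elimination problem* asks for a solution $u\in H^1(B)$ of (1.1) with

$$u|_{\partial B}\in g+\mathcal G_{N-1},\qquad \langle\partial_\nu u,f\rangle=0\quad\text{for all }f\in\mathcal F_{N-1}. \tag{2.1}$$

**Definition 2.2.** Suppose that (2.1) is uniquely solvable for each $g$. The *pivot* is the bilinear form

$$\Pi_q(f,g)=\langle\partial_\nu u,f\rangle\quad\text{on }(\mathcal F_N/\mathcal F_{N-1})\times(\mathcal G_N/\mathcal G_{N-1}).$$

The pivot depends only on $\mathcal C_q$. Put

$$m_\ell=\binom{\ell+n-2}{n-2},\qquad \mu_\ell=\ell+\frac n2 .$$

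In any bases $\Pi_q$ is an $m_N\times m_N$ matrix, and a change of bases alters $\Pi_0^{-1}\Pi_q$ by a similarity. When the spectrum of this last matrix lies in $\{|\zeta-1|<1\}$, we define

$$\rho_{N,\varepsilon}[q](x,y)=\frac{\omega_n\mu_N}{m_N}\operatorname{tr}\log\big(\Pi_0^{-1}\Pi_q\big), \tag{2.2}$$

with the principal logarithm. For real $q$ the trace equals $\log(\det\Pi_q/\det\Pi_0)$.

If $\Lambda_q$ exists, let $D_N[q]=\det(\langle\Lambda_qg_b,f_a\rangle)_{|a|,|b|\le N}$. Unique solvability of (2.1) then means $D_{N-1}[q]\neq0$. In that case $\Pi_q$ is a Schur complement, and in the bases $f_a,g_b$ with $|a|=|b|=N$,

$$\det\Pi_q=D_N[q]/D_{N-1}[q]. \tag{2.3}$$

Finally, the *Rytov transform* is the linear map

$$Rq(x,y)=\int_Bq(z)\left(\frac{|x-y|}{|z-x|\,|z-y|}\right)^{n-2}dz .$$

### 2.2. Exact linearization and reconstruction

The only a priori information is a bound $\|q\|_{L^\infty(B)}\le E_0$, with $E_0$ arbitrary. We write

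$$E=16E_0\,|x-y|^{-2}.$$

**Theorem 2.3.** *Let $N\ge\max\{1,2E\}$. There is $\varepsilon_0>0$ such that $\rho_{N,\varepsilon}[q](x,y)$ is defined for all $\varepsilon<\varepsilon_0$ and all complex $q$ with $\|q\|_{L^\infty}\le E_0$. It is holomorphic in $q$. As $\varepsilon\to0$ it converges, uniformly in $q$, to a limit $\rho_N[q](x,y)$, and*

$$\big|\rho_N[q](x,y)-Rq(x,y)\big|\le C\left(\frac{E}{\sqrt N}+\frac{E^2}{N}\right), \tag{2.4}$$

*where $C$ depends only on $n$.*

For $n=3$ we have $\omega_n\mu_N/m_N\to4\pi$, so (2.3) and (2.4) give (1.2).

To recover $q$, choose a unit vector $e$ and $c\in(0,1)$ with $\{x\in\partial B:x\cdot e>c\}\subset\Sigma$. Choose a point $p_0$ in the solid cap $\mathcal D=\{p\in B:p\cdot e>c\}$. Put

$$w(z,p)=1+|z|^2-2z\cdot p,\qquad F(p)=\int_B\frac{q(z)\,dz}{w(z,p)^{n-2}},\qquad \kappa(z)=\frac{2z}{w(z,p_0)} .$$

**Theorem 2.4.** *Every $q\in L^\infty(B;\mathbb C)$ is obtained from $\mathcal C_q$ as follows.*

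1. *For distinct $x,y\in\Sigma$, with $\beta_n=\Gamma(\frac{n-2}2)^2/\Gamma(n-2)$,*
$$\int_{[x,y]}(1-|p|^2)^{\frac{n-4}2}F(p)\,dl(p)=\frac{\beta_n}{|x-y|}\lim_{N\to\infty}\lim_{\varepsilon\to0}\rho_{N,\varepsilon}[q](x,y). \tag{2.5}$$
2. *Planar Radon inversion of (2.5) gives $F$ in $\mathcal D$.*
3. *The map $\kappa$ is a diffeomorphism of $B$ onto its image, and $q$ follows by Fourier inversion from*
$$\int_B\frac{q(z)\,e^{-i\xi\cdot\kappa(z)}}{w(z,p_0)^{n-2}}\,dz=\sum_{j=0}^\infty\frac{(n-3)!}{j!\,(n-3+j)!}\,(-i\xi\cdot\nabla)^jF(p_0),\qquad\xi\in\mathbb R^n. \tag{2.6}$$

**Remark 2.5.** The Kelvin transform carries these results to bounded, compactly supported potentials in a half-space, with data on any open part of the boundary plane. They also apply to full Cauchy data on any bounded Lipschitz domain: enclose its closure in a ball and extend $q$ by zero.

### 2.3. A convex misfit functional

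Let $\mathcal V\subset L^\infty(B;\mathbb R)$ be a subspace of finite dimension $M$, and let $\mathcal A\subset\mathcal V$ be compact and convex. An example is the class of piecewise linear potentials on a fixed finite partition, with any prescribed bound. The cells need only be measurable.

**Theorem 2.6.** *There are $M$ pairs $(x_s,y_s)$ of points of $\Sigma$ such that $\mathbf Rh=(Rh(x_s,y_s))_{s=1}^M$ is an isomorphism $\mathcal V\to\mathbb R^M$. Give $\mathcal V$ the Euclidean norm $\|h\|_*=|\mathbf Rh|$, and let*

$$0<\eta\le\frac1{8(1+\operatorname{diam}\mathcal A)} .$$

*For all large $N$, and then all small $\varepsilon$, the map $\Phi(q)=(\rho_{N,\varepsilon}[q](x_s,y_s))_{s=1}^M$ satisfies*

$$|\Phi(q_1)-\Phi(q_2)-\mathbf R(q_1-q_2)|\le\eta\|q_1-q_2\|_*,\qquad q_1,q_2\in\mathcal A. \tag{2.7}$$

*Moreover, let $q^\dagger\in\mathcal A$, and let $d\in\mathbb R^M$ be data with $|d-\Phi(q^\dagger)|\le\delta\le1$.*

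1. *The Hessian of $\mathcal J(q)=\frac12|\Phi(q)-d|^2$ is at least $\frac12$ on all of $\mathcal A$.*
2. *Let $P_{\mathcal A}$ be the nearest point projection onto $\mathcal A$. For every $q_0\in\mathcal A$, the iterates $q_{j+1}=P_{\mathcal A}\big(q_j+\mathbf R^{-1}(d-\Phi(q_j))\big)$ converge, and*
$$\|q_j-q^\dagger\|_*\le\eta^j\|q_0-q^\dagger\|_*+\frac{\delta}{1-\eta}.$$

## 3. Proof of the main results

### 3.1. Auxiliary results

The three propositions below are proved in Section 4.

#### 3.1.1. The pivot on the cylinder

Write $\Psi(z)=e^t\theta$, with $t\in\mathbb R$ and $\theta$ in the upper unit hemisphere $S_+$. Then

$$|dz|^2=\lambda^2(dt^2+d\theta^2),\qquad\lambda=\frac{|z-x|\,|z-y|}{|x-y|}\le\frac{4e^{-|t|}}{|x-y|}.$$

The points $x$ and $y$ correspond to $t=-\infty$ and $t=+\infty$. The substitution $U=\lambda^{(n-2)/2}u$ turns (1.1) into

$$\partial_t^2U+\Delta_\theta U-\tfrac{(n-2)^2}4U+QU=0,\qquad Q=\lambda^2q.$$

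Since $dz=\lambda^n\,dt\,d\theta$, we have

$$|Q(t,\theta)|\le Ee^{-2|t|},\qquad\iint Q\,dt\,d\theta=Rq(x,y). \tag{3.1}$$

We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the pairing and the norm of $L^2(S_+)$. Let $A$ be the positive square root of $-\Delta_\theta+(n-2)^2/4$ on $S_+$, with Dirichlet conditions. Its eigenvalues are $\mu_\ell$, $\ell\ge0$. The eigenspace $\mathcal E_\ell$ consists of the spherical harmonics of degree $\ell+1$ that are odd in $\theta_n$, and has dimension $m_\ell$.

Fix a real orthonormal basis with $AY_j=\nu_jY_j$. For given $N$ put

$$\mu=\mu_N,\qquad I=\{j:\nu_j<\mu\},\qquad J=\{j:\nu_j=\mu\}.$$

The Dirichlet Green function of the cylinder is $G(t,s)=(2A)^{-1}e^{-|t-s|A}$. Its weighted truncation is

$$K(t,s)=e^{-\mu(t-s)}\Big(G(t,s)-\sum_{j\in I}\frac{e^{\nu_j(t-s)}}{2\nu_j}\,Y_j\otimes Y_j\Big). \tag{3.2}$$

Let $r=t-s$. On $\mathcal E_\ell$ with $\ell\ge N$, this operator equals $e^{-\mu r-\mu_\ell|r|}/(2\mu_\ell)$. On $\mathcal E_\ell$ with $\ell<N$, it vanishes for $r\le0$ and equals $-e^{-\mu r}\sinh(\mu_\ell r)/\mu_\ell$ for $r>0$. Since $\sinh(\nu r)/\nu$ increases with $\nu$ for $r>0$,

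$$\|K(t,s)\|\le\frac1{2\mu}. \tag{3.3}$$

Let $X=L^2(\mathbb R,e^{-2|t|}dt;L^2(S_+))$. The weight has total mass one. By (3.1) and (3.3), the operator $(KQ)Z(t)=\int K(t,s)Q(s)Z(s)\,ds$ satisfies

$$\|KQ\|_{X\to X}\le\tau:=\frac E{2\mu}. \tag{3.4}$$

If $N\ge2E$, then $\tau\le1/4$. We regard each $Y_j$ as an element of $X$ independent of $t$.

**Proposition 3.1.** *Let $N\ge\max\{1,2E\}$. For small $\varepsilon$, problem (2.1) is uniquely solvable whenever $\|q\|_{L^\infty}\le E_0$. The pivot $\Pi_q$ is holomorphic in $q$, and $\Pi_0$ is invertible. In suitable bases independent of $q$, we have $\Pi_0^{-1}\Pi_q\to\mathrm{Id}+S$ as $\varepsilon\to0$, uniformly in $q$, where*

$$S_{ij}=\frac1{2\mu}\int_{\mathbb R}\big(Q\,(1-KQ)^{-1}Y_j,\,Y_i\big)\,dt,\qquad i,j\in J. \tag{3.5}$$

**Proposition 3.2.** *The function $\sigma_N=\frac{\omega_n}{2m_N}\sum_{j\in J}Y_j^2$ satisfies $\|\sigma_N-1\|_{L^1(S_+)}\le C(n)N^{-1/2}$.*

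#### 3.1.2. The Rytov transform

**Proposition 3.3.** *The function $H(p)=(1-|p|^2)^{(n-4)/2}F(p)$ is real analytic in $B$. It is integrable on every chord and on every two-dimensional plane section of $B$. For distinct $x,y\in\partial B$,*

$$\int_{[x,y]}H\,dl=\frac{\beta_n}{|x-y|}\,Rq(x,y). \tag{3.6}$$

### 3.2. Linearization, reconstruction and convexity

*Proof of Theorem 2.3.* Let $S^0_{ij}=(2\mu)^{-1}\int(QY_j,Y_i)\,dt$. By (3.1), (3.4) and the Neumann series,

$$\|S\|\le\tfrac43\tau\le\tfrac13,\qquad\|S-S^0\|\le\tfrac43\tau^2 .$$

Proposition 3.1 now shows that (2.2) is defined and holomorphic in $q$ for small $\varepsilon$. It also shows that (2.2) converges uniformly to

$$\rho_N=\frac{\omega_n\mu}{m_N}\operatorname{tr}\log(\mathrm{Id}+S).$$

The logarithmic series gives

$$\|\log(\mathrm{Id}+S)-S\|\le\frac{\|S\|^2}{2(1-\|S\|)}\le\tfrac43\tau^2 .$$

Hence $|\operatorname{tr}\log(\mathrm{Id}+S)-\operatorname{tr}S^0|\le\frac83m_N\tau^2$. After multiplication by $\omega_n\mu/m_N$ this yields

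$$\Big|\rho_N-\iint Q\,\sigma_N\,dt\,d\theta\Big|\le\frac{\omega_nE^2}{\mu}.$$

By (3.1) and Proposition 3.2, the integral differs from $Rq(x,y)$ by at most $CEN^{-1/2}$. This proves (2.4). ∎

*Proof of Theorem 2.4.* Formula (2.5) combines (2.4) and (3.6).

Since $n\ge3$, each point of $\mathcal D$ lies in a two-dimensional plane on which $p\cdot e$ is constant. This plane meets $B$ in a disc whose boundary circle lies in $\Sigma$. So (2.5) gives the integrals of $H$ over all chords of the disc. As $H$ is integrable on the disc and continuous inside it, the Fourier slice theorem recovers it. This gives $F$ in $\mathcal D$.

Differentiation under the integral sign gives

$$(\xi\cdot\nabla)^jF(p_0)=\frac{(n-3+j)!}{(n-3)!}\int_B\frac{q(z)\,(\xi\cdot\kappa(z))^j}{w(z,p_0)^{n-2}}\,dz .$$

Since $\kappa$ is bounded, summing the exponential series proves (2.6).

The map $\kappa_0(z)=2z/(1+|z|^2)$ is a diffeomorphism of $B$. We have $\kappa=\kappa_0/(1-\kappa_0\cdot p_0)$, which is $\kappa_0$ followed by a projective map that is regular on $\overline B$. Thus (2.6) is the Fourier transform of the integrable function

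$$\big(q\,w(\cdot,p_0)^{2-n}\,|\det D\kappa|^{-1}\big)\circ\kappa^{-1},$$

extended by zero outside $\kappa(B)$. This function determines $q$. ∎

*Proof of Theorem 2.6.* The preceding proof shows that $h=0$ whenever $Rh(x,y)=0$ for all distinct $x,y\in\Sigma$. Hence the functionals $h\mapsto Rh(x,y)$ span the dual of $\mathcal V$, and $M$ of them form a basis.

Choose $E_0$ larger than the supremum of $\|q+\zeta h\|_{L^\infty}$ over $q\in\mathcal A$, $h\in\mathcal V$ with $\|h\|_*=1$, and $\zeta\in\mathbb C$ with $|\zeta|\le1$. By Theorem 2.3, for large $N$ and then small $\varepsilon$, we have $|\Phi-\mathbf R|\le\eta$ at all these potentials. Cauchy's estimates in $\zeta$ give

$$|D\Phi(q)h-\mathbf Rh|\le\eta,\qquad|D^2\Phi(q)(h,h)|\le2\eta .$$

The first bound and the convexity of $\mathcal A$ prove (2.7).

It follows that $|\Phi(q)-d|\le2\operatorname{diam}\mathcal A+1$ on $\mathcal A$. Therefore

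$$D^2\mathcal J(q)(h,h)\ge(1-\eta)^2-2\eta(2\operatorname{diam}\mathcal A+1)\ge1-4\eta(1+\operatorname{diam}\mathcal A)\ge\tfrac12 .$$

The projection $P_{\mathcal A}$ does not increase distances, so (2.7) makes the iteration map a contraction of $\mathcal A$ with ratio $\eta$. This map moves $q^\dagger$ by at most $\delta$. Hence $\|q_{j+1}-q^\dagger\|_*\le\eta\|q_j-q^\dagger\|_*+\delta$, and the last assertion follows. ∎

## 4. Proof of technical propositions

### 4.1. Asymptotics of the arrays

In this subsection and the next, $N$ is fixed and $T=\log(1/\varepsilon)$ is large. Constants may depend on $n$, $N$ and $\varphi$, but not on $T$ or $q$.

Let $P(\xi)=c_n\xi_n|\xi|^{-n}$ be the Poisson kernel of $\mathbb R^n_+$. For $h\in C_c^\infty(\mathbb R^{n-1})$ put

$$V_h(t,\theta)=e^{(n-2)t/2}\int P\big(e^t\theta-(\eta,0)\big)h(\eta)\,d\eta .$$

This is the unique bounded solution of the cylinder equation with $Q=0$ and boundary values $e^{(n-2)t/2}h(e^t\theta)$. For large $t$ these values vanish, and Taylor expansion of $P$ gives

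$$V_h(t)=\sum_{\ell\ge0}e^{-\mu_\ell t}Z_\ell h,\qquad Z_\ell h=\sum_{|\alpha|=\ell}\frac{(-1)^\ell}{\alpha!}\Big(\int\eta^\alpha h\,d\eta\Big)\,\partial_{\xi'}^\alpha P\big|_{S_+}\in\mathcal E_\ell . \tag{4.1}$$

**Lemma 4.1.** *Let $\mathcal H_N=\operatorname{span}\{\varphi(\cdot-a):|a|\le N\}$. The map $h\mapsto\sum_{\ell\le N}Z_\ell h$ is an isomorphism of $\mathcal H_N$ onto $\mathcal E_0\oplus\dots\oplus\mathcal E_N$.*

*Proof.* The functions $\partial^\alpha_{\xi'}P$ are linearly independent, as the Fourier transform in $\xi'$ shows. Those with $|\alpha|=\ell$ are homogeneous of the same degree, so they restrict to a basis of $\mathcal E_\ell$. By a dimension count, it remains to show that no nonzero polynomial $p$ of degree at most $N$ annihilates $\mathcal H_N$.

Suppose that $p$ does. The polynomial $a\mapsto\int p(\eta)\varphi(\eta-a)\,d\eta$ has the same leading part as $p$. It vanishes on $\{a\in\mathbb N_0^{n-1}:|a|\le N\}$, so it is zero by Newton's interpolation formula. Hence $p=0$. ∎

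Apply the lemma with $N-1$ and with $N$. For $j\in I$, choose $h_j\in\mathcal H_{N-1}$ with $\sum_{\ell<N}Z_\ell h_j=Y_j$. For $j\in J$, choose $h_j\in\mathcal H_N$ with $\sum_{\ell\le N}Z_\ell h_j=Y_j$. Set

$$V_j(t)=e^{\nu_jT}V_{h_j}(T+t),\qquad W_j(t)=V_j(-t).$$

The function $\lambda^{(n-2)/2}f_a$ is a constant multiple of $e^{(n-2)t/2}\varphi(e^{T+t}\theta-a)$, and $\lambda^{(n-2)/2}g_a$ is its reflection under $t\mapsto-t$. Thus $V_j$ and $W_j$ correspond to harmonic functions $v_j$ and $w_j$ in $B$ whose traces are bases of $\mathcal F_N$ and $\mathcal G_N$. The traces with $j\in I$ are bases of $\mathcal F_{N-1}$ and $\mathcal G_{N-1}$. We compute the pivot in these bases.

Put

$$\psi(t)=\max\{-T,\min\{t,T\}\},\qquad d_j=e^{-(\mu-\nu_j)T}.$$

Then $d_j\le e^{-T}$ for $j\in I$, and $d_j=1$ for $j\in J$. The boundedness of $V_{h_j}$ and (4.1) give

$$\|W_j(t)\|\le Ce^{\nu_j\psi(t)}\qquad(t\in\mathbb R,\ j\in I\cup J), \tag{4.2}$$

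$$\|W_j(t)-e^{\nu_jt}Y_j\|\le Cd_je^{\mu t}\qquad(t\le T,\ j\in I), \tag{4.3}$$

$$W_j(t)\to e^{\nu_jt}Y_j\ \text{ as }T\to\infty\qquad(t\text{ fixed},\ j\in I\cup J). \tag{4.4}$$

The same statements hold for $V_j(-t)$. Since $|\psi|\le T$, we also have

$$d_je^{\pm\nu_j\psi(t)}\le e^{\pm\mu\psi(t)}. \tag{4.5}$$

Let $M_{ij}=-\langle\partial_\nu w_j,v_i\rangle$. For large $T$, the trace of $v_i$ is supported in $\{t<0\}$, and that of $w_j$ in $\{t>0\}$. Green's formula in $\{t<0\}$ therefore gives

$$M_{ij}=\big[(V_i,\partial_tW_j)-(\partial_tV_i,W_j)\big]_{t=0}=\sum_\ell2\mu_\ell\,e^{(\nu_i+\nu_j-2\mu_\ell)T}(Z_\ell h_i,Z_\ell h_j).$$

This matrix is symmetric. By the choice of the $h_j$,

$$M_{ij}=2\nu_i\delta_{ij}+O(d_id_j)\quad(i\in I,\ j\in I\cup J),\qquad M_{ij}\to2\mu\delta_{ij}\quad(i,j\in J). \tag{4.6}$$

For large $T$ the block $(M_{ij})_{i,j\in I}$ has an inverse $L$. The Neumann series shows that

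$$L_{ij}=\frac{\delta_{ij}}{2\nu_i}+O(d_id_j). \tag{4.7}$$

### 4.2. Elimination

*Proof of Proposition 3.1.* We first rewrite (2.1) as an integral equation, then bound its kernel uniformly in $T$, and finally pass to the limit.

**Step 1: the integral equation.** The substitution $u\mapsto U$ preserves the Dirichlet form on test functions. It therefore identifies $H^1_0(B)$ with $H^1_0(\mathbb R\times S_+)$. Hence the $H^1$ solutions of (1.1) with the same trace as $\sum_kc_kw_k$ correspond to the bounded $L^2(S_+)$-valued solutions of

$$U=\sum_kc_kW_k+GQU. \tag{4.8}$$

For the converse direction, note that a bounded $U$ has $QU\in L^2(\mathbb R\times S_+)$ by (3.1), so that $GQU\in H^1_0$. For such a solution, Green's formula gives

$$-\langle\partial_\nu u,v_i\rangle=\sum_kM_{ik}c_k+\int(QU,V_i)\,dt. \tag{4.9}$$

Take $g=w_j|_{\partial B}$ with $j\in J$. Problem (2.1) requires that $c_k=\delta_{jk}$ for $k\in J$, and that (4.9) vanish for $i\in I$. We solve these last equations for $(c_k)_{k\in I}$ and substitute in (4.8). Problem (2.1) becomes

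$$U_j=\widetilde W_j+G^TQU_j, \tag{4.10}$$

where

$$\widetilde W_j=W_j-\sum_{k,i\in I}W_kL_{ki}M_{ij},\qquad G^T(t,s)=G(t,s)-\sum_{k,i\in I}L_{ki}\,W_k(t)\otimes V_i(s).$$

For $g\in\mathcal G_{N-1}$ we obtain the homogeneous version of (4.10). The same substitution in (4.9) gives, for $i,j\in J$,

$$-(\Pi_q)_{ij}=\widetilde M_{ij}+\int\big(Q(t)U_j(t),\widetilde W_i(-t)\big)\,dt,\qquad\widetilde M_{ij}=M_{ij}-\sum_{k,l\in I}M_{ik}L_{kl}M_{lj}. \tag{4.11}$$

By (4.6) and (4.7), $-\Pi_0=\widetilde M\to2\mu\,\mathrm{Id}$. The coefficient of $W_k$ in $\widetilde W_j-W_j$ is $O(d_k)$. So (4.2), (4.4) and (4.5) imply

$$\|e^{-\mu\psi(t)}\widetilde W_j(t)\|\le C,\qquad e^{-\mu\psi(t)}\widetilde W_j(t)\to Y_j\quad\text{for each }t. \tag{4.12}$$

**Step 2: the kernel.** Put $K^T(t,s)=e^{-\mu\psi(t)}G^T(t,s)e^{\mu\psi(s)}$. By (4.4) and (4.7), $K^T(t,s)\to K(t,s)$ in operator norm for fixed $t,s$. We claim that

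$$\|K^T(t,s)\|\le C\qquad\text{for all }t,s. \tag{4.13}$$

By (4.2) and (4.5), the terms $O(d_id_k)$ of $L$ contribute at most $Ce^{\mu(\psi(t)-\psi(s))}$ to $G^T(t,s)$. It remains to prove the same bound for

$$G(t,s)-\sum_{k\in I}\frac1{2\nu_k}W_k(t)\otimes V_k(s). \tag{4.14}$$

Suppose first that $\psi(t)\ge\psi(s)$. Then each term of (4.14) obeys the bound separately, because $\|G(t,s)\|\le C$ and $\|W_k(t)\|\|V_k(s)\|\le Ce^{\nu_k(\psi(t)-\psi(s))}$.

Suppose next that $\psi(t)<\psi(s)$. Then $t<T$ and $s>-T$, so $t\le\psi(t)$ and $s\ge\psi(s)$. By (3.2), the operator (4.14) equals

$$e^{\mu(t-s)}K(t,s)-\sum_{k\in I}\frac1{2\nu_k}\Big[\big(W_k(t)-e^{\nu_kt}Y_k\big)\otimes V_k(s)+e^{\nu_kt}Y_k\otimes\big(V_k(s)-e^{-\nu_ks}Y_k\big)\Big].$$

The first term obeys the bound by (3.3). By (4.2) and (4.3), each bracket has norm at most

$$Cd_ke^{\mu\psi(t)}e^{-\nu_k\psi(s)}+Cd_ke^{\nu_k\psi(t)}e^{-\mu\psi(s)}.$$

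By (4.5) this is at most $Ce^{\mu(\psi(t)-\psi(s))}$. This proves (4.13).

**Step 3: the limit.** By (3.1),

$$\|(K^T-K)Q\|_{X\to X}^2\le E^2\iint\|K^T(t,s)-K(t,s)\|^2e^{-2|t|-2|s|}\,dt\,ds .$$

The right side does not depend on $q$, and it tends to zero by (3.3), (4.13) and dominated convergence. In view of (3.4), $\|K^TQ\|_{X\to X}\le1/2$ for large $T$.

For fixed $T$, the weight $e^{\mu\psi}$ is bounded above and below. By (4.13), $K^TQ$ maps $X$ into bounded functions. Hence (4.10) has exactly one bounded solution, namely

$$e^{-\mu\psi}U_j=(1-K^TQ)^{-1}\big(e^{-\mu\psi}\widetilde W_j\big).$$

This proves unique solvability of (2.1). The Neumann series and (4.11) show that $\Pi_q$ is holomorphic in $q$.

By (4.12), $e^{-\mu\psi}U_j\to(1-KQ)^{-1}Y_j$ in $X$, uniformly in $q$. Since $\psi$ is odd, also $e^{\mu\psi(t)}\widetilde W_i(-t)\to Y_i$ in $X$. Using (3.1) once more, we pass to the limit in (4.11) and obtain $-\Pi_q\to2\mu(\mathrm{Id}+S)$, uniformly in $q$. ∎

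### 4.3. The trace density

*Proof of Proposition 3.2.* The spherical harmonics of degree $N+1$ on the whole sphere form a space of dimension $m_N+m_{N+1}$. By the addition theorem, its reproducing kernel is $\omega_n^{-1}(m_N+m_{N+1})\,p_{N+1}(\theta\cdot\vartheta)$. Here $p_{N+1}$ is the Gegenbauer polynomial of index $(n-2)/2$, normalized by $p_{N+1}(1)=1$.

The odd extensions of the functions $Y_j/\sqrt2$, $j\in J$, are an orthonormal basis of the part of this space that is odd in $\theta_n$. Taking the odd part of the kernel gives

$$\sigma_N(\theta)=\frac{m_N+m_{N+1}}{2m_N}\,\big(1-p_{N+1}(1-2\theta_n^2)\big).$$

The first factor is $1+O(1/N)$. The classical estimate [Sz, §7.33]

$$|p_{N+1}(\cos\gamma)|\le C\min\{1,(N\sin\gamma)^{-(n-2)/2}\},\qquad0<\gamma<\pi,$$

implies $|p_{N+1}(\cos\gamma)|\le C(N\sin\gamma)^{-1/2}$, since $n\ge3$. In our case $\sin\gamma=2\theta_n\sqrt{1-\theta_n^2}$, and $(\sin\gamma)^{-1/2}$ is integrable on $S_+$. ∎

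### 4.4. Integrals over chords

*Proof of Proposition 3.3.* We have $w(z,p)=|z-p|^2+1-|p|^2\ge1-|p|^2$, so $F$ and $H$ are real analytic in $B$. The function $w(z,\cdot)$ is affine, and $w(z,x)=|z-x|^2$ for $x\in\partial B$.

For $a,b>0$, the beta integral gives

$$\frac{\beta_n}{(ab)^{(n-2)/2}}=\int_0^1\frac{(s(1-s))^{(n-4)/2}}{(sa+(1-s)b)^{n-2}}\,ds .$$

Take $a=|z-x|^2$, $b=|z-y|^2$ and $p=sx+(1-s)y$. Then

$$sa+(1-s)b=w(z,p),\qquad s(1-s)=\frac{1-|p|^2}{|x-y|^2},\qquad dl=|x-y|\,ds .$$

Multiplying by $|x-y|^{n-3}q(z)$ and integrating over $B$ gives (3.6), provided Fubini's theorem applies.

To check this, note that $\lambda^{-1}\le|z-x|^{-1}+|z-y|^{-1}$. Hence $R|q|(x,y)\le C(n)\|q\|_{L^\infty}$. Tonelli's theorem, applied to $|q|$, justifies the exchange of integrals and gives

$$\int_{[x,y]}|H|\,dl\le\frac{C(n)\|q\|_{L^\infty}}{|x-y|}.$$

In a disc of radius $r$, the chord at distance $s$ from the centre has length $2\sqrt{r^2-s^2}$. The reciprocal of this length is integrable in $s$. Therefore $H$ is integrable on every plane section of $B$. ∎
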